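# Semisimple pre-Tannakian categories of arbitrary growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field we construct semisimple pre-Tannakian categories in which the length of the $n$-th tensor power of a simple object exceeds any prescribed function of $n\ge2$. This answers a question of Etingof and Snowden. We also determine which sequences $\dim\operatorname{End}(X^{\otimes n})$ occur in semisimple pre-Tannakian categories, up to a factor $\exp(O(n^2\log n))$: they are the log-convex ones. Every sufficiently log-convex sequence is asymptotic to the length of $X^{\otimes n}$ for some $X$.

## 1. Introduction

A *pre-Tannakian category* over a field $k$ is a $k$-linear abelian rigid symmetric monoidal category with bilinear tensor product, in which objects have finite length, Hom spaces are finite dimensional, and $\operatorname{End}(\mathbf 1)=k$. For an object $X$ put
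$$\varphi_X(n)=\operatorname{length}(X^{\otimes n}),\qquad \psi_X(n)=\dim_k\operatorname{End}(X^{\otimes n}).$$
Snowden [Sn, Question 1.1], following Etingof, asks how fast $\varphi_X$ can grow.

### Previous results

The growth rates in this list ignore constant factors in the exponents.

- The interpolation categories of Deligne–Milne [DM] and Deligne [De] have growth $\exp(n\log n)$. Knop's categories [Kn] reach $\exp(n^2)$.
- Snowden [Sn] turns a semisimple pre-Tannakian category over a finite field into one in characteristic $0$ with exponentially larger growth. Applied to the Delannoy category [HS, HSS], this gives his main theorem: growth $\exp(\exp(n\log n))$ occurs. The construction cannot be iterated, because it changes the characteristic.
- The introduction of [HS] records that Kriz's quantum Delannoy categories [Kr1] are the fastest-growing known examples in positive characteristic, and that Snowden's construction applied to them gives the fastest in characteristic $0$. The rates are $\exp(n^2)$ and $\exp(\exp(n^2))$. I know of no later improvement.
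- Kriz [Kr2] constructed non-abelian rigid tensor categories of arbitrary growth. They contain nilpotent endomorphisms of nonzero trace, so they do not embed in pre-Tannakian categories.

### New results

Throughout, $k$ is an arbitrary field and $\mathbb N=\{0,1,2,\dots\}$.

**Theorem A.** *For every function $f:\mathbb N\to\mathbb N$ there is a semisimple pre-Tannakian category over $k$ with a simple object $L$ such that $\varphi_L(n)\ge f(n)$ for all $n\ge2$.*

We can also control the growth from above. Call $f:\mathbb N\to\mathbb R_{>0}$ *log-convex* if $f(n)^2\le f(n-1)f(n+1)$ for all $n\ge1$.

**Theorem B.**

*(a) If $X$ is a nonzero object of a semisimple pre-Tannakian category, then $\psi_X$ is log-convex.*

*(b) Conversely, let $f$ be log-convex with $f(0)=f(1)=1$. There is a semisimple pre-Tannakian category over $k$ with an object $X$ such that*
$$f(n)\le\varphi_X(n)\le\psi_X(n)\le(3n)^{4n^2}f(n)\qquad(n\ge1).$$

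Normalizing a log-convex function as in (b) changes it only by a factor $\exp(O(n))$. So, up to a factor $\exp(O(n^2\log n))$, log-convexity is the only constraint on $\psi_X$ in the semisimple case. Under a stronger convexity hypothesis the error factor disappears.

**Theorem C.** *Suppose $f:\mathbb N\to\mathbb R_{>0}$ satisfies*
$$\frac1{n^2\log n}\,\log\frac{f(n+1)f(n-1)}{f(n)^2}\longrightarrow\infty .$$
*Then there is a semisimple pre-Tannakian category over $k$ with an object $X$ such that $\varphi_X(n)/f(n)\to1$.*

This applies to $\exp(n^\alpha)$ for every real $\alpha>4$, to $2^{2^n}$, and to a tower of $n$ twos.

The examples in all three theorems come from one family. For a sequence $s=(s_1,s_2,\dots)$ in $\mathbb N$, put
$$N_i=2s_i+1,\qquad P_s(n)=\prod_{i=1}^{2n-1}N_i^{\,2n-i},\qquad c_n=(2n)^{4n^2}.$$

**Theorem D.** *For every $s$ there is a semisimple pre-Tannakian category $\mathcal C_s$ over $k$, generated by a self-dual object $X_s$, such that*
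$$P_s(n)\le\varphi_{X_s}(n)\le\psi_{X_s}(n)\le c_nP_s(n)\qquad(n\ge1).$$
*Every simple object of $\mathcal C_s$ has endomorphism ring $k$, and $\varphi_{X_s}$ and $\psi_{X_s}$ do not depend on $k$.*

### The idea and its sources

In an ultrametric space, $m$ points determine at most $m-1$ distances. We take an infinite tower of ordered ultrametric spaces $\Omega_0,\Omega_1,\dots$, in which the distances in $\Omega_{i-1}$ lie in $\mathbb Q\times\Omega_i$. We mark $s_i$ points in the $i$-th copy of $\mathbb Q$.

An $m$-tuple in $\Omega_0$ can detect these marked points only if $m>i$. So the number of orbits on $m$-tuples is finite for every $m$, but can grow as fast as we like. The main step is to show that the tower carries an analogue of integration with respect to Euler characteristic, for which every orbit has measure $\pm1$.

The passage from such an integral to a tensor category is due to Harman and Snowden [HS], as is the idea of proving semisimplicity using traces modulo $p$. We reprove what we need of it. Passing from a tuple to its consecutive distances is the device behind the Erdős–Hajnal stepping-up lemma (see [EHR]). Ordered ultrametric spaces with a separate sort of distances are used to build $\omega$-categorical structures in [KNS]. Measures on other tree-like structures are studied in [HNS, CR].

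## 2. The tower

Let $\Gamma$ be a totally ordered set, and let $H(\Gamma)$ be the set of finitely supported functions $\Gamma\to\mathbb Q$. For $x\ne y$ in $H(\Gamma)$, let $d(x,y)$ be the largest $\gamma$ with $x(\gamma)\ne y(\gamma)$. Declare $x<y$ if $x(\gamma)<y(\gamma)$ for this $\gamma$. This is the usual total order on a Hahn sum. It has three properties.

- **(H1)** If $x<y<z$, then $d(x,z)=\max(d(x,y),d(y,z))$.
- **(H2)** For all $a\in H(\Gamma)$ and $\gamma\in\Gamma$ there are $x<a<y$ with $d(x,a)=d(a,y)=\gamma$.
- **(H3)** If $a<b$ and $\max(u,v)=d(a,b)$, there is $x$ with $a<x<b$, $d(a,x)=u$ and $d(x,b)=v$.

Property (H1) holds because positive leading coefficients cannot cancel. For (H2) take $a\pm1_{\{\gamma\}}$. For (H3) take $a+1_{\{u\}}$, $b-1_{\{v\}}$ or $(a+b)/2$, according as $u<v$, $u>v$ or $u=v$.

For a totally ordered set $Z$, put $T(Z)=H(\mathbb Q\times Z)$. Here the product is ordered lexicographically, comparing the $\mathbb Q$-coordinate first. Extension by zero makes $T$ a functor on order embeddings. It commutes with increasing unions, because supports are finite. Hence the union $\Omega$ of the chain
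$$\varnothing\to T(\varnothing)\to T^2(\varnothing)\to\cdots$$
is a nonempty countable ordered set with an order isomorphism $\Omega\cong H(\mathbb Q\times\Omega)$.

Let $M$ be the disjoint union of copies $\Omega_i$ $(i\ge0)$ of $\Omega$ and copies $Q_i$ $(i\ge1)$ of $\mathbb Q$. We call these sets the *sorts*. Put $\Gamma_i=Q_i\times\Omega_i$, ordered lexicographically. We regard $d$ as a function from pairs of distinct points of $\Omega_i$ to $\Gamma_{i+1}$. It satisfies (H1)–(H3).

Let $G$ be the group of permutations of $M$ that preserve each sort and its order and commute with $d$. Write $G_A$ for the pointwise stabilizer of $A\subset M$.

Call $A\subset M$ *closed* if, for all $i$ and all distinct $x,y\in A\cap\Omega_i$, both coordinates of $d(x,y)$ lie in $A$. A *base* is a closed set that has finitely many points in each $Q_i$ and finitely many points in $\bigcup_i\Omega_i$. A base may be infinite. An *isomorphism* of bases is a bijection preserving sorts, orders and $d$.

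For a finite tuple $x$ in $M$, let $A\langle x\rangle$ be the smallest closed set containing $A$ and the entries of $x$. An element of $\Gamma_i$ counts as a tuple of length two.

For a nonempty finite set or increasing tuple $F=\{x_1<\dots<x_m\}$ in $\Omega_i$, put
$$D(F)=(d(x_1,x_2),\dots,d(x_{m-1},x_m))\in\Gamma_{i+1}^{m-1}.$$
By (H1), the tuple $D(F)$ determines all distances in $F$, and each of them is an entry of $D(F)$.

**Lemma 2.1.** *Let $A$ be a base and $Y$ a finite product of sorts.*

*(a) For $x\in Y$, the set $A\langle x\rangle$ is a base. The set $A\langle x\rangle\setminus A$ is finite, and its size and the indices of the sorts it meets are bounded in terms of $A$ and $Y$.*

*(b) Every isomorphism between bases extends to an element of $G$.*

*(c) The group $G_A$ has finitely many orbits on $Y$.*

*Proof.* (a) Form the closure one level at a time, starting at $\Omega_0$. A set of $m\ge1$ points in $\Omega_i$ forces at most $m-1$ points into each of $Q_{i+1}$ and $\Omega_{i+1}$. So beyond the last $\Omega_i$ met by $A$ or $x$, the number of points in $\Omega_i$ strictly decreases until it is zero.

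(b) Since $M$ is countable, a back-and-forth argument reduces us to extending an isomorphism $\sigma:A\to B$ to $A\langle x\rangle$, for $x\in M$. Add the new points one at a time: first those in the sorts $Q_i$, then those in the sorts $\Omega_i$ in order of decreasing $i$. Every intermediate set is a base. So we may assume that $x\notin A$ and that $A\cup\{x\}$ is a base.

If $x\in Q_i$, use that $\mathbb Q$ is dense and has no endpoints. If $x\in\Omega_i$ and $A\cap\Omega_i=\varnothing$, send $x$ to any point of $\Omega_i$.

Otherwise $x$ has one or two neighbours in $A\cap\Omega_i$. By (H2) or (H3), the corresponding gap of $B\cap\Omega_i$ contains a point $x'$ with $d(\sigma a,x')=\sigma d(a,x)$ for each neighbour $a$. By (H1) the same equation then holds for all $a\in A\cap\Omega_i$. Send $x$ to $x'$.

(c) By (b), the orbit of $x$ is determined by the isomorphism type of $(A\langle x\rangle,x)$ over $A$. There are finitely many such types, by (a) and because $A$ is finite in each sort. ∎

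**Lemma 2.2.** *Let $A$ be a base, and let $F,F'$ be nonempty finite subsets of $\Omega_i$ containing $A\cap\Omega_i$.*

*(a) We have $A\langle F\rangle=A\langle D(F)\rangle\sqcup(F\setminus A)$.*

*(b) Let $\sigma:F\to F'$ be an order-preserving bijection fixing $A\cap\Omega_i$ pointwise. Then $\sigma$ extends to an element of $G_A$ if and only if $D(F)$ and $D(F')$ lie in the same $G_A$-orbit.*

*Proof.* The base $A\langle D(F)\rangle$ agrees with $A$ in all sorts of index at most $i$. Its union with $F$ is closed by (H1). This proves (a).

The condition in (b) is clearly necessary. Conversely, suppose $\tau\in G_A$ carries $D(F)$ to $D(F')$. Then $\tau$ on $A\langle D(F)\rangle$ and $\sigma$ on $F$ together define an isomorphism $A\langle F\rangle\to A\langle F'\rangle$. Apply Lemma 2.1(b). ∎

## 3. The integral

Functions in this section take values in a fixed commutative ring. For a base $A$ and a finite tuple $y$, put
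$$\varepsilon_A(y)=(-1)^{|A\langle y\rangle\setminus A|}.$$
For a $G_A$-invariant function $h$ on a finite product of sorts $Y$, define
$$I_A(h)=\sum_{y\in G_A\backslash Y}\varepsilon_A(y)\,h(y),$$
where the sum runs over orbit representatives.

The stabilizer of $y$ in $G_A$ is $G_{A\langle y\rangle}$, and $\varepsilon_A(y,z)=\varepsilon_A(y)\,\varepsilon_{A\langle y\rangle}(z)$. Therefore, for a $G_A$-invariant function $h$ on $Y\times Z$,
$$I_A(h)=I_A\big(y\mapsto I_{A\langle y\rangle}(h(y,\cdot))\big).\tag{3.1}$$

For $a\in\Omega_i$ and a function $g$ on $\Gamma_{i+1}$, define a function $g_a^+$ on $\Omega_i$ by
$$g_a^+(x)=\begin{cases}g(d(a,x))&\text{if }x>a,\\0&\text{otherwise.}\end{cases}$$
Define $g_a^-$ in the same way using $x<a$.

**Proposition 3.1.**

*(a) If $A\subset B$ are bases and $h$ is $G_A$-invariant, then $I_A(h)=I_B(h)$.*

*(b) If $a\in A\cap\Omega_i$ and $g$ is a $G_A$-invariant function on $\Gamma_{i+1}$, then $I_A(g_a^\pm)=-I_A(g)$.*

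*Proof.* By (3.1) and induction on the number of factors, it suffices to prove (a) for functions on a single sort.

Fix $r$. For the rest of the proof we consider only bases disjoint from $\Omega_j$ for all $j\ge r$. Any given base has this property for large $r$. Call a sort $Y$ *good* if the following hold for all such bases $A\subset B$:

1. $I_A(h)=I_B(h)$ for every $G_A$-invariant function $h$ on $Y$;
2. $I_A(1_Y)=-1$, and $I_A(1_{<a})=-1$ for every $a\in A\cap Y$.

The $G_A$-orbits on $Q_i$ are the points of $A\cap Q_i$, with sign $+1$, and the complementary open intervals, with sign $-1$. Subdividing an interval replaces $-1$ by $-1+1-1$. So each $Q_i$ is good.

If $A\cap\Omega_i=\varnothing$, then $\Omega_i$ is a single $G_A$-orbit, with sign $-1$. In particular $\Omega_i$ is good for $i\ge r$.

We now assume that $\Omega_{i+1}$ is good. We show that (b) holds on $\Omega_i$ and that $\Omega_i$ is good. Descending induction on $i$ then finishes the proof. Write $\Gamma=\Gamma_{i+1}$.

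*Step 1: integration on $\Gamma$.* For $q\in Q_{i+1}$ we have $A\langle q\rangle=A\cup\{q\}$, which is again one of the bases under consideration. Both factors of $\Gamma$ are good, so (3.1) gives
$$I_A(g)=I_B(g)\quad\text{for every $G_A$-invariant $g$ on }\Gamma.\tag{3.2}$$
Let $\delta=(q,w)\in\Gamma$ have both coordinates in $A$. The elements below $\delta$ form the set
$$(\{q'<q\}\times\Omega_{i+1})\ \sqcup\ (\{q\}\times\{w'<w\}).$$
By (3.1), the two pieces contribute $(-1)(-1)$ and $(+1)(-1)$. Thus
$$I_A(1_\Gamma)=1,\qquad I_A(1_{<\delta})=0,\qquad I_A(1_{\le\delta})=1.\tag{3.3}$$

*Step 2: proof of (b).* Let $A\cap\Omega_i=\{a_1<\dots<a_m\}$ with $m\ge1$, and put $\delta_j=d(a_j,a_{j+1})$. Split the open interval $(a_j,a_{j+1})$ into the set $U_j$ where $d(x,a_{j+1})=\delta_j$ and the set $V_j$ where $d(x,a_{j+1})<\delta_j$. On $V_j$ we have $d(a_j,x)=\delta_j$. Consider the maps
$$\begin{aligned}
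\{x>a_m\}&\to\Gamma,&x&\mapsto d(a_m,x),\\
U_j&\to\{\gamma\le\delta_j\},&x&\mapsto d(a_j,x),\\
V_j&\to\{\gamma<\delta_j\},&x&\mapsto d(x,a_{j+1}).
\end{aligned}$$
They are surjective by (H2) and (H3). Apply Lemma 2.2 with $F=\{a_1,\dots,a_m,x\}$. It shows that each map induces a bijection on $G_A$-orbits and reverses the sign $\varepsilon_A$.

We prove $I_A(g^+_{a_j})=-I_A(g)$, for all $g$ at once, by descending induction on $j$. The first map gives the case $j=m$. For $j<m$, write $\delta=\delta_j$. There are four contributions to $I_A(g_{a_j}^+)$.

- The set $U_j$ contributes $-I_A(g\,1_{\le\delta})$.
- The set $V_j$ contributes $-g(\delta)I_A(1_{<\delta})=0$.
- The point $a_{j+1}$ contributes $g(\delta)$.
- For $x>a_{j+1}$ we have $d(a_j,x)=\max(\delta,d(a_{j+1},x))$. Apply the inductive hypothesis to $\gamma\mapsto g(\max(\delta,\gamma))$ and use (3.3). These points contribute $-g(\delta)-I_A(g\,1_{>\delta})$.

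The sum is $-I_A(g)$, as required. Exchanging left and right in $\Omega_i$ in this argument gives the formula for $g^-_{a_j}$.

Taking $g=1$ gives $I_A(1_{<a_j})=I_A(1_{>a_j})=-1$, and hence $I_A(1_{\Omega_i})=-1$. The case $A\cap\Omega_i=\varnothing$ was treated above. So condition 2 holds for $\Omega_i$.

*Step 3: condition 1 for $\Omega_i$.* If $A\cap\Omega_i=\varnothing$, then $h$ is constant, and condition 2 for $A$ and for $B$ gives the result.

Otherwise, we claim that the $G_A$-invariant functions on $\Omega_i$ are spanned by the functions $1_{\{a_j\}}$ and $g_{a_j}^\pm$, with $g$ invariant under $G_A$. By Step 2 and (H1), the following orbits have indicator functions of the form $g_{a_j}^{\pm}$:

- each orbit outside $[a_1,a_m]$;
- each orbit in an interval $(a_j,a_{j+1})$ on which the distance to one endpoint is less than $\delta_j$.

Exactly one orbit in $(a_j,a_{j+1})$ remains, the one on which both distances equal $\delta_j$. The indicator function of the whole interval is $1_{>a_j}-1_{>a_{j+1}}-1_{\{a_{j+1}\}}$, which lies in the span. This proves the claim.

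Both $I_A$ and $I_B$ take the value $1$ on $1_{\{a_j\}}$. By Step 2 for $A$ and for $B$, and by (3.2),
$$I_A(g^\pm_{a_j})=-I_A(g)=-I_B(g)=I_B(g^\pm_{a_j}).$$
So $\Omega_i$ is good. ∎

Call a function *smooth* if it is $G_A$-invariant for some base $A$. Any two bases lie in a third, by Lemma 2.1(a). So we may define
$$\int_Y h(y)\,dy=I_A(h)$$
for smooth $h$, independently of $A$.

This integral is linear and $G$-invariant. Each point has measure $1$, and the $G_A$-orbit of $y$ has measure $\varepsilon_A(y)=\pm1$. By (3.1), Fubini's theorem holds, in either order of integration. Proposition 3.1(b) becomes
$$\int_{x>a}g(d(a,x))\,dx=-\int_{\Gamma_{i+1}}g(\gamma)\,d\gamma\qquad(a\in\Omega_i,\ g\text{ smooth}).\tag{3.4}$$
We extend the integral additively to finite disjoint unions.

## 4. The categories

Fix $s$. Let $S$ be the base consisting of the points $1,\dots,s_i$ of $Q_i$ for every $i\ge1$, and put $G_s=G_S$.

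Following [HS], define a $k$-linear category $\mathcal P_s$. It has an object $[Y]$ for each finite disjoint union $Y$ of powers $\Omega_0^n$, $n\ge0$. A morphism $[Y]\to[Z]$ is a $G_s$-invariant function $K:Z\times Y\to k$. Composition is
$$(KK')(z,x)=\int K(z,y)K'(y,x)\,dy.$$
Identity morphisms are the indicator functions of diagonals. Direct sum is disjoint union. The tensor product is given by
$$[Y]\otimes[Y']=[Y\times Y'],\qquad (K\otimes K')((z,z'),(y,y'))=K(z,y)K'(z',y').$$
The associativity, unit and symmetry constraints are the indicator functions of the graphs of the usual bijections. The indicator function of the diagonal in $Y\times Y$ serves as evaluation and coevaluation. It makes $[Y]$ self-dual, and the dual of a morphism is its transpose.

All the axioms follow as for finite matrices, from linearity, Fubini's theorem and the fact that points have measure $1$. Hom spaces are finite dimensional by Lemma 2.1(c), and $\operatorname{End}(\mathbf 1)=k$.

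The same formulas with integer coefficients define a ring $E(Y)$ with $\operatorname{End}([Y])=E(Y)\otimes k$. It has a $\mathbb Z$-basis consisting of the indicator functions of the $G_s$-orbits on $Y^2$.

**Proposition 4.1.** *The ring $E(Y)$ is a finite product of matrix rings over $\mathbb Z$.*

*Proof.* We first show that $E(Y)\otimes\mathbb F_p$ is semisimple for every prime $p$. Put $\operatorname{tr}K=\int K(y,y)\,dy$. For orbits $O,O'$ on $Y^2$, the number $\operatorname{tr}(1_O1_{O'})$ is $\pm1$ if $O'$ is the transpose of $O$, and is $0$ otherwise. So the form $\operatorname{tr}(KK')$ is nondegenerate modulo $p$.

For $K\in E(Y)\otimes\mathbb F_p$, Fubini's theorem gives
$$\operatorname{tr}(K^p)=\sum_{y\in G_s\backslash Y^p}\varepsilon_S(y)\,K(y_1,y_2)K(y_2,y_3)\cdots K(y_p,y_1).$$
Cyclic rotation acts on $G_s\backslash Y^p$ and preserves the summand. So, modulo $p$, only the orbits fixed by rotation contribute.

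If the orbit of $y$ is fixed, some $\sigma\in G_s$ satisfies $\sigma y_j=y_{j+1}$ for all $j\in\mathbb Z/p$. The group $G_s$ preserves a total order on $Y$: order the components, and order each component lexicographically. An order-preserving permutation of a finite set is trivial, so $y_1=\dots=y_p$. Hence
$$\operatorname{tr}(K^p)=\sum_{y\in G_s\backslash Y}\varepsilon_S(y)K(y,y)^p=\operatorname{tr}K.$$
It follows that nilpotent elements have trace zero. The radical therefore lies in the kernel of the trace form, and so it is zero.

The rest is standard arithmetic. Since $\mathbb F_p$ is perfect, every $E(Y)\otimes\mathbb F_p$ is separable. A module-finite algebra that is separable modulo every maximal ideal of the base ring is separable [DI, Theorem II.7.1]. A separable algebra is Azumaya over its centre, and its centre is separable [DI, Theorem II.3.8].

The centre of $E(Y)$ is thus finite étale over $\mathbb Z$. By Minkowski's theorem it is a product of copies of $\mathbb Z$. Finally, every Azumaya algebra over $\mathbb Z$ is a matrix ring, because $\operatorname{Br}(\mathbb Z)=0$ and projective $\mathbb Z$-modules are free. ∎

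Let $\mathcal C_s$ be the Karoubi envelope of $\mathcal P_s$, and let $X_s=[\Omega_0]$. Rigidity passes to the Karoubi envelope.

By Proposition 4.1, every endomorphism algebra in $\mathcal C_s$ is a product of matrix algebras over $k$. So every object is a finite sum of indecomposables, each with endomorphism ring $k$. If $U,V$ are non-isomorphic indecomposables, then $\operatorname{Hom}(U,V)$ lies in the radical of $\operatorname{End}(U\oplus V)$, and so it vanishes.

Thus $\mathcal C_s$ is a semisimple pre-Tannakian category generated by $X_s$. Proposition 4.1 also shows that $\varphi_{X_s}$ and $\psi_{X_s}$ do not depend on $k$. To prove Theorem D, it remains to establish its inequalities.

## 5. Growth estimates

Write $o(Y)$ for the number of $G_s$-orbits on $Y$. For an ordered set $Y$, write $Y^{(m)}$ for the set of strictly increasing $m$-tuples. By construction and semisimplicity,
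$$\varphi_{X_s}(n)\le\psi_{X_s}(n)=o(\Omega_0^{2n}).$$

### Counting orbits

Let $e(m,j)$ be the number of surjections from an $m$-element set to a $j$-element set. For $m\ge1$, sorting the entries of a tuple gives
$$o(\Omega_i^m)=\sum_{j=1}^m e(m,j)\,o(\Omega_i^{(j)}).\tag{5.1}$$
For $m\ge0$ we also have
$$o(\Omega_i^{(m+1)})=o(\Gamma_{i+1}^m)=o(Q_{i+1}^m)\,o(\Omega_{i+1}^m).\tag{5.2}$$

The first equality in (5.2) follows from (H2) and Lemma 2.2(b). For the second, let $q\in Q_{i+1}^m$ and $w\in\Omega_{i+1}^m$. The base $S\langle q,w\rangle$ is the union of $S\langle w\rangle$ and the entries of $q$. It has no points in $\Omega_i$, so none of its distances involves $Q_{i+1}$. By Lemma 2.1(b), we can therefore move $q$ and $w$ independently within their orbits.

**Lemma 5.1.** *Put $\Pi_i(m)=\prod_{j=1}^{m-1}N_{i+j}^{\,m-j}$. For $m\ge1$,*
$$\Pi_i(m)\le o(\Omega_i^{(m)})\le o(\Omega_i^m)\le m^{m^2}\Pi_i(m).$$

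*Proof.* An $m$-tuple in an ordered set has one of $\sum_je(m,j)\le m^m$ order patterns. An orbit on $Q_i^m$ is determined by the order pattern and the orbits of the entries, and $o(Q_i)=N_i$. So
$$N_i^m\le o(Q_i^m)\le m^mN_i^m.$$
The number $o(\Omega_i^{(j)})$ is nondecreasing in $j$, because every increasing tuple can be extended. So (5.1) gives
$$o(\Omega_i^{(m)})\le o(\Omega_i^m)\le m^m\,o(\Omega_i^{(m)}).$$
Now induct on $m$, for all $i$ at once. For $m=1$ every term in the lemma is $1$. The inductive step follows from (5.2), the identity $\Pi_i(m+1)=N_{i+1}^m\Pi_{i+1}(m)$, and the inequality
$$(m+1)^{m+1}m^mm^{m^2}\le(m+1)^{(m+1)^2}.\qquad∎$$

Since $\Pi_0(2n)=P_s(n)$, this proves the upper bound in Theorem D.

### A large commutative subalgebra

**Lemma 5.2.** *The algebra $\operatorname{End}(X_s^{\otimes n})$ contains at least $P_s(n)$ nonzero pairwise orthogonal idempotents.*

*Proof.* Let $W$ be the set of pairs $(u,\delta)\in\Gamma_1^n\times\Gamma_1^{n-1}$ in which every entry of $u$ is less than every entry of $\delta$. Put $r=2n-1$. Then $W$ contains $\Gamma_1^{(r)}$.

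The tuples in $\Gamma_1^r$ with distinct entries form $r!\,o(\Gamma_1^{(r)})$ orbits. They include the tuples with distinct $\Omega_1$-coordinates. By the proof of (5.2), the latter form $o(Q_1^r)\cdot r!\,o(\Omega_1^{(r)})$ orbits. Hence
$$o(W)\ge o(\Gamma_1^{(r)})\ge N_1^r\,\Pi_1(r)=P_s(n).$$

For $x,y\in\Omega_0^n$ with $x_j<y_j$ for all $j$, put $u(x,y)=(d(x_j,y_j))_{j=1}^n$. Write $x\prec y$ if, in addition, $x$ is increasing and $(u(x,y),D(x))\in W$.

If $x\prec y$, with $u=u(x,y)$ and $\delta=D(x)$, then (H1) shows that
$$x_1<y_1<x_2<y_2<\dots<x_n<y_n,$$
with consecutive distances $u_1,\delta_1,u_2,\dots,\delta_{n-1},u_n$. In particular $y$ is increasing and $D(y)=D(x)$. It follows that $\prec$ is transitive, and that
$$u(x,z)=\max(u(x,y),u(y,z))\quad\text{coordinatewise, if }x\prec y\prec z.\tag{5.3}$$
By (H2) and Lemma 2.2(b), the orbits of pairs $x\prec y$ correspond bijectively to the orbits on $W$.

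Let $R\subset\operatorname{End}(X_s^{\otimes n})$ be the space of invariant functions supported on the pairs $x\prec y$. It has dimension $o(W)$, and transitivity shows that it is closed under composition. Each $K\in R$ is given, for $x\prec y$, by
$$K(x,y)=g_K(u(x,y),D(x))$$
for a unique invariant function $g_K$ on $W$.

Fix $(v,\delta)\in W$. Let $\Lambda=\Lambda_1\times\dots\times\Lambda_n$, where each $\Lambda_j$ is either $\{\gamma<v_j\}$ or $\{\gamma\le v_j\}$. Then $\Lambda\times\{\delta\}\subset W$. Define a linear functional on $R$ by
$$\chi_{\Lambda,\delta}(K)=(-1)^n\int_\Lambda g_K(u,\delta)\,du.$$
Apply Fubini's theorem, and (3.4) in each coordinate. For every increasing $x$ with $D(x)=\delta$, we get
$$\chi_{\Lambda,\delta}(K)=\int_{\{y\,:\,x\prec y,\ u(x,y)\in\Lambda\}}K(x,y)\,dy.\tag{5.4}$$

If $x\prec y\prec z$, then by (5.3), $u(x,z)$ lies in $\Lambda$ exactly when $u(x,y)$ and $u(y,z)$ both do. Also $D(y)=\delta$. So in (5.4) for a product $KK'$ we may integrate first over $z$ and then over $y$, which gives
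$$\chi_{\Lambda,\delta}(KK')=\chi_{\Lambda,\delta}(K)\,\chi_{\Lambda,\delta}(K').$$

Since $1_{\le v_j}-1_{<v_j}=1_{\{v_j\}}$, the alternating sum of $\chi_{\Lambda,\delta}(K)$ over the $2^n$ choices of $\Lambda$ is $\pm g_K(v,\delta)$. So, as $(v,\delta)$ and $\Lambda$ vary, these multiplicative functionals have zero common kernel. They therefore span $R^*$. Choosing a basis among them gives an algebra isomorphism $R\cong k^{o(W)}$. ∎

Lemma 5.2 gives $\varphi_{X_s}(n)\ge P_s(n)$. This completes the proof of Theorem D.

### Changing one parameter

**Lemma 5.3.** *Let $n\ge2$.*

*(a) The number $\varphi_{X_s}(n)$ depends only on $s_1,\dots,s_{2n-1}$.*

*(b) Suppose $t=s_{2n-2}\ge1$, and let $s'$ be obtained from $s$ by replacing this entry by $t+1$. Then*
$$\varphi_{X_{s'}}(n)\le(1+3c_n/t)\,\varphi_{X_s}(n).$$

*Proof.* Iterating (5.1) and (5.2) expresses $\psi_{X_s}(n)$ as a linear combination of products
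$$\prod_{i=1}^{2n-1}o(Q_i^{m_i}),\qquad 0\le m_i\le2n-i,$$
with nonnegative coefficients independent of $s$. So $\psi_{X_s}(n)$ depends only on $s_1,\dots,s_{2n-1}$.

For $m=0,1,2$, the number $o(Q_i^m)$ equals $1$, $2s_i+1$ and $4s_i^2+6s_i+3$, respectively. So, as a function of $s_{2n-2}$, the number $\psi_{X_s}(n)$ is a polynomial of degree at most two with nonnegative coefficients.

Whenever $s\le s'$ termwise, we have $G_{s'}\subset G_s$. The integral does not depend on the base, so $E=\operatorname{End}(X_s^{\otimes n})$ is a unital subalgebra of $E'=\operatorname{End}(X_{s'}^{\otimes n})$.

(a) Compare a sequence with the one obtained by setting all entries of index at least $2n$ to zero. The two algebras are nested and have the same dimension, so they are equal. The algebra determines the length.

(b) Write $\varphi,\psi$ and $\varphi',\psi'$ for the values at $n$ for $s$ and $s'$. Decompose $1\in E$ as a sum of $\varphi$ orthogonal primitive idempotents $e_a$. Each $e_aEe_a$ is one dimensional, and $e_aEe_b\subset e_aE'e_b$ for all $a,b$. Hence
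$$\varphi'\le\sum_a\dim e_aE'e_a\le\varphi+(\psi'-\psi).$$
The polynomial description gives $\psi'\le(1+1/t)^2\psi\le(1+3/t)\psi$. Theorem D gives $\psi\le c_n\varphi$. Together these prove (b). ∎

## 6. Proofs of Theorems A, B and C

In a semisimple pre-Tannakian category, $\langle U,V\rangle=\dim\operatorname{Hom}(U,V)$ extends to an inner product on the real Grothendieck group. Duality and symmetry give
$$\|V^{\otimes a}\otimes(V^*)^{\otimes b}\|^2=\psi_V(a+b).\tag{6.1}$$

From now on we take $s_i=0$ for odd $i$, and write $t_n=s_{2n-2}$ for $n\ge2$. Put $X=X_s$ and $P=P_s$. Then $P(0)=P(1)=1$, and for $n\ge2$,
$$P(n)=\prod_{j=2}^n(2t_j+1)^{2(n-j+1)},\qquad \frac{P(n)P(n-2)}{P(n-1)^2}=(2t_n+1)^2.\tag{6.2}$$

### Proof of Theorem A

Take $t_n=3^nf(n)$. We first decompose $X$, by the same calculation as in the Delannoy category [HSS].

Since $s_1=0$, equation (5.2) gives $o(\Omega_0^{(2)})=1$. So $\operatorname{End}(X)$ has basis $1,U,U^{\top}$, where $U$ is the indicator function of $\{x<y\}$. Let $J=1+U+U^\top$. This is the constant function with value $1$, so it factors through the unit object.

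By (3.3) and Proposition 3.1(b), every open half-line in $\Omega_0$ has measure $-1$. Hence so does every interval $(x,z)$ with $x<z$. Therefore
$$U^2=-U,\qquad UU^\top=U^\top U=-J.$$
It follows that $1+U$, $1+U^\top$ and $-J$ are nonzero orthogonal idempotents with sum $1$. As $\operatorname{End}(X)$ is three dimensional,
$$X\cong L\oplus L^*\oplus\mathbf 1,$$
where $L$, the image of $1+U$, is simple.

The function $\psi_L$ is nondecreasing, because tensoring with a nonzero object is faithful. Expand $X^{\otimes n}$ into $3^n$ summands. The triangle inequality and (6.1) give $\psi_X(n)^{1/2}\le3^n\psi_L(n)^{1/2}$. Also $\psi_L\le\varphi_L^2$, since simple objects have endomorphism ring $k$. So for $n\ge2$,
$$\varphi_L(n)\ge3^{-n}\psi_X(n)^{1/2}\ge3^{-n}P(n)^{1/2}\ge3^{-n}(2t_n+1)\ge f(n).\qquad∎$$

### Proof of Theorem B

(a) For any nonzero object $V$, duality gives $\psi_V(n)=\langle V^{\otimes(n-1)},V^{\otimes n}\otimes V^*\rangle$. The Cauchy–Schwarz inequality and (6.1) give $\psi_V(n)^2\le\psi_V(n-1)\psi_V(n+1)$.

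(b) For $n\ge2$ put $r_n=f(n)f(n-2)/f(n-1)^2\ge1$. Then $f(n)=\prod_{j=2}^nr_j^{\,n-j+1}$. Let $2t_n+1$ be the least odd integer that is at least $\sqrt{r_n}$, so that
$$r_n\le(2t_n+1)^2\le9r_n.$$
By (6.2), $f(n)\le P(n)\le3^{n(n-1)}f(n)$. Now apply Theorem D and the inequality $3^{n(n-1)}c_n\le(3n)^{4n^2}$. ∎

### Proof of Theorem C

Choose $t_2,t_3,\dots$ in turn, taking $t_n$ to be the least nonnegative integer for which $\varphi_X(n)\ge f(n)$. By Lemma 5.3(a), this condition does not involve the later choices. It can be met, since $\varphi_X(n)\ge(2t_n+1)^2$.

For $n\ge2$ we have
$$P(n)\ge f(n)/c_n,\qquad\text{and}\qquad P(n)\le9f(n)\ \text{ if }t_n>0.\tag{6.3}$$
The first inequality follows from Theorem D. For the second, lower $t_n$ by one. This makes $\varphi_X(n)$, and hence $P(n)$, less than $f(n)$, and it divides $P(n)$ by at most $9$.

Infinitely many $t_n$ are positive. Otherwise $\log P(n)=O(n)$, and (6.3) bounds $\log f(n)$ above by $O(n^2\log n)$. But the second differences of $\log f$ eventually exceed $n^2$, so $\log f(n)$ is eventually at least a positive multiple of $n^4$.

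If $n\ge3$ and $t_n>0$, then (6.2) and (6.3) give
$$(2t_{n+1}+1)^2=\frac{P(n+1)P(n-1)}{P(n)^2}\ge\frac1{81\,c_{n+1}^2}\cdot\frac{f(n+1)f(n-1)}{f(n)^2}.$$
By hypothesis, the right side eventually exceeds every fixed power of $c_{n+1}$. So for all large $n$, the condition $t_n>0$ implies $t_{n+1}>c_{n+1}^2$. By induction, $t_n>c_n^2$ for all large $n$.

For such $n$, apply Lemma 5.3(b) with $t=t_n-1\ge c_n^2$. By the minimality of $t_n$,
$$f(n)\le\varphi_X(n)\le(1+3/c_n)\,f(n).$$
Hence $\varphi_X(n)/f(n)\to1$. ∎
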